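\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cd}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title{Geodesic collapse implies blow-up for wave map flow on a two torus}
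\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Slow wave maps from a flat two-torus to $S^2$ follow geodesics in the moduli space of holomorphic maps, and some of these geodesics end in finite time with the collapse of a lump. It is proved that every non-grazing collapse of a single lump is shadowed by smooth wave maps which blow up, with initial data tangent to the moduli space, and that the geodesic gives the blow-up time to leading order. No symmetry is assumed. The blow-up survives arbitrary small smooth perturbations of the data once one real parameter is adjusted. The same is proved for a slowly shrinking unit lump on the plane.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a flat two-torus. A map $\phi:\R\times\Sigma\ra S^2\subset\R^3$ is a wave map if
\beq\label{wm}
\phi_{tt}-\Delta\phi+(|\phi_t|^2-|\nabla\phi|^2)\phi=0.
\eeq
In degree $n\geq2$ the conserved energy is at least $4\pi n$, and the minimizers are the static holomorphic maps, or $n$-lumps. These form a manifold $\M_n$. Ward \cite{war}, following Manton \cite{man}, proposed that slow solutions should track geodesics of the $L^2$ metric on $\M_n$. Speight \cite{spe} proved this on the torus by adapting a method of Stuart \cite{stu}: if the initial velocity is tangent to $\M_n$ and of size $\eps$, the solution converges to the geodesic on an interval $[0,\tau_*]$ of the slow time $\tau=\eps t$.

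The most striking prediction of the approximation lies beyond this interval. The space $\M_n$ is geodesically incomplete \cite{spe98,sadspe}, because a lump can shrink to a point in finite time. It is natural to ask whether the wave maps then blow up, and when. As explained in \cite{spe}, the convergence theorem does not decide this. Indeed the approximation fails in the last stage of a collapse, where radiation changes the rate \cite{bct,raprod}.

Blow-up has long been seen numerically \cite{lpz,bct}, also without symmetry \cite{frapet}, and it can occur only by concentration of a harmonic sphere \cite{stetat,djkm}. It was first constructed by Krieger, Schlag and Tataru \cite{kst}, Rodnianski and Sterbenz \cite{rodste}, and Rapha\"el and Rodnianski \cite{raprod}. These solutions are co-rotational, as are the recent bubble trees of \cite{kripal}, and the fate of the degree one collapse under non-symmetric perturbations is singled out in \cite{raprod} as an open problem. The closest result known to us is that of Krieger, Miao and Schlag \cite{kms}. They perturb, without symmetry, certain solutions from \cite{kst} whose regularity is just above the energy class and which carry a shock on the light cone. Their perturbations vanish near the shock, and the result does not apply to smooth solutions. In higher dimensions, where blow-up is self-similar, stability without symmetry is known \cite{donmos}.

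This paper proves that geodesic collapse does imply blow-up. A geodesic $\psi:[0,\tau_0)\ra\M_n$ with $\tau_0<\infty$ has an $L^2$ limit $\psi_*=\psi(\tau_0)$, which is holomorphic. We say that $\psi$ {\em collapses simply} if $\psi_*$ has degree $n-1$ and $\sup|d\psi(\tau)|=O((\tau_0-\tau)^{-\kappa})$ for some $\kappa<2$. The second condition excludes grazing incidence on the boundary of $\M_n$. Such geodesics are plentiful for every $n\geq3$ (Proposition \ref{simple}). Let $U:\C\ra S^2$ be the unit lump, given in a stereographic coordinate by $w=1/z$.

\begin{thm}[Main Theorem]\label{main}
Let $\psi:[0,\tau_0)\ra\M_n$ collapse simply, and let $\delta,K>0$. Then there exist a connected open neighbourhood $\OO$ of $(\psi(0),\dot\psi(0))$ in $T\M_n$ of diameter less than $\delta$, nonempty open subsets $\OO_\pm\subset\OO$, and $\eps_*>0$ such that the following holds for all $\eps\in(0,\eps_*)$.

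Call Cauchy data close to a set $A\subset T\M_n$ if they lie within $K\eps^2$, in $H^2\times H^1$, of $(\psi_0,\eps\psi_1)$ for some $(\psi_0,\psi_1)\in A$. Take any path of smooth data, continuous in $H^2\times H^1$, which is close to $\OO$ throughout, starts close to $\OO_-$ and ends close to $\OO_+$. Then the path contains data whose solution $\phi$ blows up at a finite time $T$, and
\begin{itemize}
\item[(i)] $|\eps T-\tau_0|<\delta$;
\item[(ii)] $\|\phi(t)-\psi(\min\{\eps t,\tau_0\})\|_{L^2}<\delta$ for all $t\in[0,T)$;
\item[(iii)] for $t$ near $T$ there are points $x(t)$, convergent as $t\ra T$, and widths $\lambda(t)$ with $(T-t)^{1+\delta}\leq\lambda(t)\leq\delta(T-t)$, such that $\phi(t,x(t)+\lambda(t)z)$ is within $\delta$ of a rotation of $U$ in $H^1(|z|<1/\delta)$.
\end{itemize}
\end{thm}

The path may be chosen exactly tangent to $\M_n$. Hence there are $(\psi_0^\eps,\psi_1^\eps)\in T\M_n$, converging to $(\psi(0),\dot\psi(0))$, such that the wave map with data $(\psi_0^\eps,\eps\psi_1^\eps)$ blows up at a time $T_\eps$ with $\eps T_\eps\ra\tau_0$. The proof also applies to the problem raised in \cite{raprod}.

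\begin{thm}[Collapse on the plane]\label{plane}
For all $\delta,K>0$ the following holds when $\eps$ is small enough. Take a path of smooth data on $\R^2$, parametrized by $\alpha\in[-\frac15,\frac15]$ and continuous in $H^2\times H^1(|z|<4/\eps)$. Suppose it stays within $K\eps^2$, in this norm, of the Cauchy data at $t=0$ of $U(z/(1-\eps e^{i\alpha}t))$. Then for some $\alpha$ the solution in the cone $|z|+t<3/\eps$ blows up, at a time $T$ with $|\eps T-1|<\frac1{10}$, in the manner (iii).
\end{thm}

For $\alpha=0$ the unperturbed data describe a co-rotational lump shrinking at speed $\eps$. So this collapse persists under all perturbations of size $K\eps^2$, provided the spin of the lump is retuned.

We do not construct an approximate solution. Instead we estimate $q=\cd_+\phi$, which measures the failure of $\phi$ to be holomorphic. That this quantity obeys a wave equation with repulsive potential, and should be controlled at the level of $\phi\in H^2$, is an idea of \cite{rodste,raprod}. Three further ingredients are needed without symmetry.

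First, the signs which close the co-rotational estimates are not available. We show instead that each dangerous term is compact, and so is small on time average by the RAGE theorem.

Second, the lump may travel much faster than it shrinks. We therefore define $q$ in the rest frame of the lump, changing the Lorentz frame whenever the width has halved. The time slices stay fixed.

Third, we need a law of motion. The scale and phase of a unit lump form a complex number $\mu$, and $\cd_\mu U(z/\mu)$ just fails to be square integrable \cite{war}. An $L^2$ bound on the acceleration of the field thus forces $\ddot\mu=0$ in the limit. So $\mu$ moves almost in a straight line at every scale, and a connectedness argument aims it at zero. Arguments of this last kind are standard \cite{cmm}, and the phase is known to cost one parameter for equivariant Schr\"odinger maps \cite{mrr}.

We should say what is not proved. A parameter is needed, in the sense that almost all nearby tangent data avoid the singularity as $\eps\ra0$ (Remark \ref{generic}). But we do not show, for fixed $\eps$, that the blow-up data form a hypersurface, nor do we find the sharp rate. Theorem \ref{main} says nothing about $n=2$, since $\M_1$ is empty and lumps cannot then collapse singly.

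Section \ref{sec:mod} studies geodesics near the boundary of $\M_n$. Section \ref{sec:frame} derives the first order system in a moving frame, and section \ref{sec:prelim} collects some analytic tools. Estimates on a time slice are proved in section \ref{sec:coerce}, and their growth is controlled in section \ref{sec:energy}. Section \ref{sec:collapse} follows a narrow lump into the singularity. Section \ref{sec:proof} joins this to the adiabatic phase and proves both theorems. An appendix gives the asymptotics of the $L^2$ metric.

\section{The moduli space near a collapsing lump}\label{sec:mod}

Fix $n\geq3$, $\psi_*\in\M_{n-1}$ and $x_*\in\Sigma$. Choose a stereographic coordinate $w$ whose pole is a regular value of $\psi_*$ other than $\psi_*(x_*)$, and let $w_0=w(\psi_*(x_*))$. With $Z$ the Weierstrass zeta function, consider the maps
\beq\label{chart}
w(z)=c+\sum_{j=1}^{n-1}r_jZ(z-z_j)+\mu\{Z(z-x)-Z(z-z_1)\},\qquad\sum_jr_j=0.
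\eeq
Write $y=(c,r_j,z_j,x)$ and $\omega=(\mu,y)$. Let $(0,y_*)$ be the point where $x=x_*$ and (\ref{chart}) represents $\psi_*$. Near this point, and for $\mu\neq0$, $\omega$ is a holomorphic coordinate on $\M_n$, and $\sup|d\psi|$ is comparable to $1/|\mu|$. Put $\ell=\log(1/|\mu|)$, and let $\VV$ denote any of $\mu\cd_\mu$, $\bar\mu\cd_{\bar\mu}$, $\cd_y$, $\cd_{\bar y}$. The next lemma is proved in the appendix.

\begin{lemma}\label{metric}
Near $(0,y_*)$ the $L^2$ metric is comparable to $\ell|d\mu|^2+|dy|^2$, and the geodesic equation has the form
\beq\label{geo}
\ddot\omega=F_1(\omega)\dot\mu^2/\mu+F_2(\omega)(\dot\omega,\dot\omega),
\eeq
where $F_1$ and $\VV F_1$ tend to $0$ uniformly as $\mu\ra0$, and $F_2$ and $\VV F_2$ are bounded.
\end{lemma}

So for geodesics of bounded speed, $\dot\omega$ is bounded and $\zeta=\mu/\dot\mu$ satisfies
\beq\label{zeta}
\dot\zeta=1+o(1)+O(|\zeta|^2/|\mu|)\qquad\mbox{as }\mu\ra0.
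\eeq
We write $s=\tau_0-\tau$ for the slow time remaining.

\begin{prop}\label{simple}
(a) If $\psi$ collapses simply then, in some chart (\ref{chart}), $\omega\ra(0,y_*)$ and $\zeta/s\ra-1$ as $s\ra0$.

(b) Given $\omega$ near $(0,y_*)$ and $\dot y$ in a bounded set, there is $\dot\mu$ with $|\dot\mu|=\ell^{-1/2}$ such that the geodesic with data $(\omega,\dot\omega)$ collapses simply.
\end{prop}

\begin{proof}
(a) The degree drops by one, so along some sequence of times $\psi(\tau)\ra\psi_*$ locally uniformly away from a single point $x_*$. These maps have $n-1$ simple poles near those of $\psi_*$, and one more, of small residue, near $x_*$. So $\omega\ra(0,y_*)$ along the sequence. The remaining length tends to zero, so the whole geodesic converges, and $cs^\kappa\leq|\mu|\leq Cs$.

Since $\cd_\tau\log|\mu|=\Re(1/\zeta)$, the upper bound forces $|\zeta|\leq2s$ for some arbitrarily small $s$. Fix $\theta\in(0,1)$, and suppose that $\theta s\leq|\zeta+s|\leq3s$ at a small value $s=s'$. For $\theta s'/8\leq s\leq s'$ we have $|\mu|\gg s'^2$, so by (\ref{zeta}) $\zeta+s$ changes by $o(s')$. This remains true for $s\leq\theta s'/8$, because as long as it is true, $|\zeta|\geq\theta s'/2$ and $\log|\mu|$ changes by at most $\frac14$. Then $\mu\not\ra0$, a contradiction. Hence $|\zeta+s|/s$ eventually avoids $[\theta,3]$, and by continuity it is eventually less than $\theta$.

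(b) Let $\theta=\arg(-\zeta)$, and let $\theta(0)$ range over $[-\frac1{10},\frac1{10}]$. Initially $|\zeta|^2/|\mu|=\ell|\mu|$ is small. While $|\theta|\leq\frac1{10}$, (\ref{zeta}) shows that $|\zeta|^2/|\mu|$ decreases, that $|\zeta|$ decreases at a rate close to $1$, and that $\dot\theta=(\sin\theta+o(1))/|\zeta|$. So $\theta$ can only leave the interval transversally. The initial values which lead to exit at the two ends form disjoint nonempty open sets, so some geodesic never exits. On it $\zeta\ra0$ in finite time, and $s^{1.1}\leq|\mu|\leq s^{0.9}$ for small $s$.
\end{proof}

We next show that nearby geodesics pass the boundary on both sides.

\begin{prop}\label{sides}
Let $\psi$ collapse simply, let $\tau_1$ be close enough to $\tau_0$, and let $\delta>0$. For every $\tau_2\in(\tau_1,\tau_0)$ close enough to $\tau_0$, there is a connected open neighbourhood $\OO$ of $(\psi(0),\dot\psi(0))$ with the following properties. Its geodesics $\wt\psi$ exist on $[0,\tau_2]$, stay within $\delta/2$ of $\psi$ in $T\M_n$ on $[0,\tau_1]$, and satisfy
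\beq\label{tube}
|\wt\omega-\omega|<\tfrac14|\mu|,\qquad|\dot{\wt\omega}-\dot\omega|<\tfrac1{100}|\dot\mu|\qquad\mbox{on }[\tau_1,\tau_2].
\eeq
The subsets $\OO_\pm$ on which $\pm\Im(\wt\mu/\mu)(\tau_2)>\frac16$ are both nonempty.
\end{prop}

\begin{proof}
Let $\OO$ be the component containing $\psi$ of the open set defined by these inequalities. Put $s_j=\tau_0-\tau_j$ and $\mu_2=\mu(\tau_2)$. For $\sigma\in[-1,1]$ we seek a geodesic $\omega+f$ on $[\tau_1,\tau_2]$ with
$$
\dot f(\tau_1)=0,\qquad f(\tau_2)=(i\sigma\mu_2/5,0).
$$
Use the norm $\|f\|=\sup(s_2/s)^{1/2}\max\{|f|,s|\dot f|\}$. By Proposition \ref{simple}, $|\mu|\geq|\mu_2|(s/s_2)^{1/2}$. So on the ball $\|f\|\leq|\mu_2|/4$ we have $|f|\leq|\mu|/4$ and $|\dot f|\leq|\dot\mu|/3$. There, by Lemma \ref{metric} and $|\mu|\geq cs^\kappa$, the right side of (\ref{geo}) is Lipschitz with constant $\eta s^{-2}$ in $\omega$ and $\eta s^{-1}$ in $\dot\omega$, where $\eta\ra0$ as $\tau_1\ra\tau_0$. Integrating once from $\tau_1$ and once from $\tau_2$ gives a self-map of the ball with Lipschitz constant at most $8\eta$.

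Its fixed point depends continuously on $\sigma$ and vanishes for $\sigma=0$. It satisfies $\|f\|\leq(1+C\eta)|\mu_2|/5$ and $s|\dot f|\leq C\eta|\mu|$, so (\ref{tube}) holds. Finally $|f(\tau_1)|\leq|\mu_2|(s_1/s_2)^{1/2}\ra0$ as $\tau_2\ra\tau_0$. Hence these geodesics extend back to $\tau=0$, close to $\psi$, and form a path in $\OO$ from $\OO_-$ to $\OO_+$.
\end{proof}

\section{The first order system in a moving frame}\label{sec:frame}

Let $\phi$ be a smooth wave map of degree $n$. Then $\phi^{-1}TS^2$ is a hermitian line bundle, on which $i$ acts as $\phi\times$. We write $\bar uu'$ for the hermitian product, $D$ for the induced connection, $\|\cdot\|_r$ for the $L^r$ norm on a time slice, and $\|\cdot\|=\|\cdot\|_2$. The curvature is $[D_X,D_Y]=-i\,\Im(\ol{X\phi}\,Y\phi)$. The {\em excess} $\Theta\geq0$, defined by
$$
\Theta^2=\|\phi_t\|^2+\|\cd_1\phi+i\cd_2\phi\|^2=2(\mbox{energy}-4\pi n),
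$$
is conserved.

For small $v\in\C=\R^2$ let $X_0,X_1,X_2$ be the image of $\cd_t,\cd_1,\cd_2$ under the boost of velocity $v$. Thus $X_0=\Gamma(\cd_t+v\cdot\nabla)$ with $\Gamma=(1-|v|^2)^{-1/2}$. These constant vector fields are well defined on $\R\times\Sigma$. Write $D_j=D_{X_j}$, $\cd_\pm=X_1\pm iX_2$, $D_\pm=D_1\pm iD_2$, and
$$
p=X_0\phi,\qquad q=X_1\phi+iX_2\phi,\qquad a=X_1\phi-iX_2\phi.
$$
Then $\|p\|+\|q\|\leq C(\Theta+|v|)$ when $\Theta\leq1$, and
\beq\label{phit}
\phi_t=\Gamma(p-\tfrac12va-\tfrac12\bar vq).
\eeq
The wave map equation is Lorentz invariant and $D$ is torsion free, so
\beq\label{first}
P:=D_0p=D_-q=D_+a,\qquad Q:=D_0q=D_+p,\qquad D_0a=D_-p.
\eeq
Commuting $D_0$ with $D_\pm$ gives
\beq\label{second}
D_0P=D_-Q+\tfrac12(p\bar q-\bar pa)q,\qquad D_0Q=D_+P+\tfrac12(p\bar a-\bar pq)p.
\eeq
Our basic norm is $N=(\|P\|^2+\|Q\|^2)^{1/2}$.

The vector fields $\hat X_j=X_j-v_jX_0=\cd_j+O(|v|^2)$ are tangent to the time slices. We mark the operators built from them by a hat, so $\hat D_+=D_+-vD_0$ and $\hat D_-=D_--\bar vD_0$. Then
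\beq\label{tang}
\hat D_+p=Q-vP,\qquad\hat D_-q=P-\bar vQ,\qquad\hat D_+a=P-vD_-p.
\eeq
Integration by parts gives, for any section $u$, the Bochner formula
\beq\label{boch}
\|\hat D_\mp u\|^2=\|\hat Du\|^2\pm\frac14\int(|a-\bar vp|^2-|q-vp|^2)|u|^2.
\eeq
Here $\hat Du$ denotes both tangential derivatives, while $Du$ will denote all three derivatives.

\begin{lemma}[Energy identity]\label{energy}
Let $\EE=N^2-\Re\int\{2\bar v\bar PQ+\bar q(\bar a-v\bar p)p^2\}$. Then
\begin{align}
|\EE-N^2|&\leq|v|N^2+\|p\|_4^2\|aq\|+|v|\,\|p\|_4^3\|q\|_4,\label{E1}\\
|d\EE/dt|&\leq CN(\|p\|_4\|aq\|_4+\|p\|_6^3+\|q\|_6^3).\label{E2}
\end{align}
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. By (\ref{second}),
$$
X_0(|P|^2+|Q|^2)=\Re\{2\cd_-(\bar PQ)+\bar Q\bar ap^2+\bar P(p\bar q-\bar pa)q-|p|^2\bar Qq\},
$$
and by (\ref{first}),
$$
\bar Q\bar ap^2=X_0(\bar q\bar ap^2)-\cd_+(\bar q\bar pp^2)-2\bar q\bar apP+|p|^2\bar Pp+2|p|^2\bar qQ.
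$$
Now integrate over $\Sigma$. The integrals of $X_0f$, $\cd_+f$ and $\cd_-f$ are respectively $1$, $v$ and $\bar v$ times $\Gamma\frac d{dt}\int f$.
\end{proof}

The frame with velocity $v'=v+\Delta v$ differs from the frame $v$ by a boost of velocity $\Delta v(1+O(|v|+|v'|))$ and a rotation through an angle $O(|v||\Delta v|)$. Hence
\beq\label{change}
\begin{split}
p'&=p+\tfrac12(1+O(|v|+|v'|))\Delta v\,a+O(|\Delta v|)(p,q),\\
q'&=q+O(|\Delta v|)(p,q)+O(|\Delta v|^2)a,\qquad a'=a+O(|\Delta v|)(p,q,a),
\end{split}
\eeq
where the error terms are linear combinations with constant coefficients. Since $P'=D_-'q'$ and $Q'=D_0'q'$, it follows that
\beq\label{Nchange}
N'\leq N+C|\Delta v|(\|Dp\|+\|Dq\|)+C|\Delta v|^2\|Da\|.
\eeq

It remains to define the parameters of the lump. The {\em width} $\lambda$ of $\phi(t)$ is the unique number such that
$$
\max_x\int_\C\left(1-\frac{|z-x|^2}{\lambda^2}\right)_+\frac12|\nabla\phi|^2=4\pi(1-\log2),
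$$
and any maximizing $x$ is a {\em centre}. The width depends continuously on $\phi(t)\in H^1$. The {\em expansion rate} and {\em residual velocity} are the complex numbers
\beq\label{hV}
h=-2\,\frac{\int|a|^2\bar a\,D_-p}{\int|a|^4},\qquad V=-2\,\frac{\int|a|^2\bar a\,p}{\int|a|^4}.
\eeq
They depend continuously on $v$ and on the data in $H^2\times H^1$.

To see what these mean, take $v=0$ and $\phi=U((z-x(t))/\mu(t))$ on the plane. Then $|a|=4|\mu|/(|\mu|^2+|z-x|^2)$ and $p=-\frac12(\dot\mu\mu^{-1}(z-x)+\dot x)a$. Since $D_+a=0$, we have $\cd_-|a|^4=2|a|^2\bar aD_-a$. It follows that the centre is $x$ and
\beq\label{model}
\lambda=|\mu|,\qquad h=\dot\mu/\mu,\qquad V=\dot x.
\eeq

\section{Analytic preliminaries}\label{sec:prelim}

In sections \ref{sec:prelim}--\ref{sec:collapse} we fix a holomorphic map $\psi_*$ of degree $n-1\geq0$, and consider maps of degree $n$. Constants depend only on $\Sigma$ and $\psi_*$ unless stated otherwise.

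We use the standard local theory \cite{klasel}, which passes to the torus by finite speed of propagation. Smooth data have a unique smooth solution. It continues as long as its $H^2\times H^1$ norm is bounded, and it depends continuously on the data in this norm.

The map $u\mapsto u-i\,\phi\times u$ embeds $\phi^{-1}TS^2$ complex linearly in the trivial bundle $\C^3$, and $Xu-D_Xu=O(|X\phi||u|)$. Convergence of sections along different maps is understood through this embedding. Since $|\nabla|u||\leq C|\hat Du|$, the usual Sobolev inequalities hold for sections. Let $B_\rho(x)$ denote the disc of radius $\rho$ about $x$, and $B_\rho=B_\rho(0)$.

\begin{lemma}\label{cauchy}
On any flat torus of injectivity radius at least $\rho$, for every function $f$, section $u$ and set $\Omega$,
\begin{align}
\|f\|_4&\leq C(\|\hat\cd_+f\|_{4/3}+\rho^{-1/2}\|f\|),\label{C1}\\
\|u\|_4&\leq C\Big(\rho^{1/2}\|\hat D_\pm u\|+\rho^{-1/2}\|u\|+\big\||\nabla\phi|u\big\|_{L^{4/3}(\Omega)}\nonumber\\
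&\qquad\qquad+\|u\|_4\sup_x\|\nabla\phi\|_{L^2(B_\rho(x)\setminus\Omega)}\Big),\label{C2}
\end{align}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Truncating the Cauchy kernel gives $f=K*\hat\cd_\pm f+k*f$, where $|K|\leq C/|z|$, $|k|\leq C\rho^{-2}$, and both are supported in $B_\rho$. Convolution with $K$ maps $L^{4/3}$ to $L^4$ with norm at most $C$, and $L^2$ to $L^4$ with norm at most $C\rho^{1/2}$. Convolution with $k$ maps $L^2$ to $L^4$ with norm at most $C\rho^{-1/2}$. For a section there is a further term $K*O(|\nabla\phi||u|)$. To bound the part coming from outside $\Omega$, cover the torus by discs of radius $\rho$ with bounded overlap, use H\"older's inequality on each, and sum fourth powers.
\end{proof}

\begin{lemma}[A single lump]\label{lump}
Suppose $\|\phi_k-\psi_*\|+\|\cd_1\phi_k+i\cd_2\phi_k\|\ra0$. Then the widths $\lambda_k$ tend to $0$. If $x_k$ are centres, a subsequence of $\phi_k(x_k+\lambda_kz)$ converges strongly in $H^1_{loc}$ to a rotation of $U$. Further, for fixed $\rho\leq1\leq R$,
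$$
\limsup_k\sup_x\int_{B_\rho(x)\setminus B_{R\lambda_k}(x_k)}|\nabla\phi_k|^2\leq C(\rho^2+R^{-2}).
$$
\end{lemma}

\begin{proof}
We use the following fact (\cite[Appendix E]{bcl}, \cite{gms}). If maps from a surface to $S^2$ converge weakly in $H^1$ then, along a subsequence, their Jacobians converge as measures to the Jacobian of the limit plus finitely many atoms with masses in $4\pi\Z$.

Here the energy density and the Jacobian differ by $o(1)$ in $L^1$. So the atoms are positive, and counting degrees shows that there is exactly one, of mass $4\pi$. Hence $\lambda_k\ra0$. The rescaled maps converge weakly to a holomorphic map of energy at most $4\pi$. The definition of width now excludes atoms, so the convergence is strong, and the limit has width $1$ and centre $0$. It therefore has degree one and is a rotation of $U$. Its energy accounts for the whole of the original atom, which gives the last claim.
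\end{proof}

\begin{lemma}[Mean local decay]\label{rage}
For every $\eta>0$ there is $T$ such that, along any degree one holomorphic map $\C\ra S^2$ of width in $[\frac14,2]$, every finite energy solution of $D_t^2u=D_+D_-u$ satisfies
$$
\frac1T\int_0^T\|au\|_4\,dt\leq\eta\left(\|D_tu\|^2+\|D_1u\|^2+\|D_2u\|^2+\tfrac14\|au\|^2\right)^{1/2}.
$$
\end{lemma}

\begin{proof}
By scaling it suffices to show, for the map $U$, that the best constant tends to zero as $T\ra\infty$. We have $-D_+D_-=-D_1^2-D_2^2+\frac14|a|^2$. The logarithmic Hardy inequality bounds $\int_{|z|>2}|u|^2/(|z|\log|z|)^2$ by the energy. It follows that compactly supported data are dense in the energy space, on which the evolution is therefore a unitary group. Since $a=O(|z|^{-2})$, it also follows that $u\mapsto au\in L^4$ is compact.

The group has no eigenvectors. Zero frequency is excluded because the energy is definite. In radial gauge, each angular mode of an eigenfunction of nonzero frequency would be a square integrable solution of a radial Schr\"odinger equation at positive energy, with potential $O(|z|^{-2})$. This is impossible.

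The claim is now the uniform form of the RAGE theorem \cite[Section XI.17]{reesim}: for a unitary group $S(t)$ without eigenvectors and a compact operator $A$, the average of $\|AS(t)f\|$ over $[0,T]$ tends to zero uniformly for $\|f\|\leq1$.
\end{proof}

\section{Coercivity at the scale of the lump}\label{sec:coerce}

A {\em state} consists of a smooth solution at one time, a frame $v$, and a number $e\geq\max\{\Theta,|v|\}$. We put
$$
b=\lambda|h|,\qquad\nu=\lambda N.
$$
Thus $b$ is the speed at which the complex size of the lump is changing. In {\em lump units} we place a centre at $0$ and divide lengths and times by $\lambda$. The torus becomes $\Sigma/\lambda$, while $|h|$ becomes $b$ and $N$ becomes $\nu$. The $L^2$ norms of $p,q,a$ do not change.

\begin{prop}\label{static}
There are $\delta_0,C,C_*>0$ with the following property. Let a state have $\|\phi-\psi_*\|+e\leq\delta_0$ and $\nu\leq e$. Then
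\beq\label{bv}
b\leq Ce,\qquad|v+V|\leq\tfrac12C_*(\Theta+e^2).
\eeq
Moreover, if $b+|V|+\nu+\sqrt{e\nu}+e\sqrt\lambda\leq\beta\leq1$, then in lump units
\begin{align}
\|a\|+\|Da\|&\leq C,\label{Sa}\\
\|Dp\|+\|p\|_4+\|p\|_6+\|q\|_4+\|q\|_6&\leq C\beta,\label{Sp}\\
\|Dq\|+\|aq\|+\|aq\|_4&\leq C(\nu+\beta^2),\label{Sq}
\end{align}
and, for $R\geq1$ such that $B_{2R}$ embeds in $\Sigma/\lambda$,
\beq\label{tail}
\|aq\|_{L^4(|z|>2R)}\leq C\big(\|a\|_{L^4(|z|>R)}+R^{-1/2}+\lambda^{1/2}+e+\beta\big)(\nu+\beta^2).
\eeq
\end{prop}

\begin{proof}
By Lemma \ref{lump} we can choose $\rho_0,R_0,\delta_0$ so that the last term of (\ref{C2}) is absorbed by the left side in two cases. One is $\rho=\rho_0$ and $\Omega=\emptyset$. The other is $\rho\leq\rho_0/\lambda$ and $\Omega=B_{R_0}$.

{\em Step 1: the bounds on $a$.} The first case, with (\ref{tang}), gives $\|p\|_4+\|q\|_4\leq Ce$ and $\|a\|_4\leq C(1+e\|Dp\|)$. Then (\ref{boch}) gives $\|Dp\|\leq Ce(1+e\|Dp\|)$. Hence $\|Dp\|\leq Ce$ and $\|a\|_4\leq C$, and (\ref{Sa}) follows from (\ref{boch}). In particular $a$ is bounded in $L^r$ for each $r\in[2,\infty)$. By the definition of width, $\|a\|_4\geq1/C$. So $b\leq Ce$, and substituting (\ref{phit}) into the formula for $V$ gives the rest of (\ref{bv}).

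{\em Step 2: convergence of $h$ and $V$.} Consider states with $\|\phi-\psi_*\|+e\ra0$. By Lemma \ref{lump} and (\ref{Sa}), a subsequence of $a$ converges in $L^r_{loc}$ for every $r<\infty$. On a unit square $S$ we have $\|a\|_{L^r(S)}^r\leq C\|a\|_{L^2(S)}^2(\|a\|_{L^2(S)}+\|Da\|_{L^2(S)})^{r-2}$. Summing over $S$ and using Lemma \ref{lump},
\beq\label{atail}
\|a\|^r_{L^r(|z|>R)}\leq CR^{-2}+o(1),\qquad r=4,6.
\eeq
Suppose that some multiples $c_kp_k$ converge in $L^2_{loc}$, and that $c_k(\|p_k\|_4+\|Dp_k\|)$ is bounded. Then, by (\ref{atail}), $c_kh_k$ and $c_kV_k$ converge to the values of (\ref{hV}) at the limit.

{\em Step 3: the bounds on $p$.} Use the second case of (\ref{C2}) with $\rho=\min\{e/\nu,\rho_0/\lambda\}$, and then (\ref{boch}). This gives
\beq\label{ploc}
\|p\|_4\leq C(\beta+\|p\|_{L^2(B_{R_0})}),\qquad\|Dp\|\leq C(\nu+\|p\|_4).
\eeq
If $\|p\|_4\leq C\beta$ fails for every choice of $C$ and $\delta_0$, there is a sequence as in Step 2 with $\|p\|_4/\beta\ra\infty$. By (\ref{ploc}) and (\ref{tang}), a subsequence of $p/\|p\|_4$ converges to a nonzero holomorphic section, in $L^4$, along a rotation of $U$. Such a section is $a$ times an entire function, which must have degree at most one. It is therefore $-\frac12(h_\infty z+V_\infty)a$. But $h_\infty=V_\infty=0$ by Step 2 and (\ref{model}), a contradiction.

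{\em Step 4: the bounds on $q$.} For $q$, the term $|a|^2$ in (\ref{boch}) has the good sign, so
$$
\|Dq\|+\|aq\|\leq C(\nu+\|p\|_4^2+\|q\|_4^2).
$$
Ladyzhenskaya's inequality on $\Sigma/\lambda$ gives $\|q\|_4^2\leq C(e\|Dq\|+e^2\lambda)$. Together these bound the first two terms of (\ref{Sq}), and give $\|q\|_4\leq C\beta$. The $L^6$ bounds follow from $\|u\|_6^3\leq C\|u\|_4^2(\|Du\|+\|u\|_4)$.

Finally, the function $f=a\bar q$ satisfies $\hat\cd_+f=(\hat D_+a)\bar q+a\ol{\hat D_-q}$. The first term has $L^{4/3}$ norm at most $C(\nu+e\beta)\beta$. So (\ref{C1}), with $\rho=\rho_0/\lambda$, completes (\ref{Sq}). For (\ref{tail}), apply the same inequality to $(1-\chi(z/R))f$, where $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. The derivative of the cutoff contributes at most $CR^{-1/2}\|f\|$.
\end{proof}

We fix $C_*\geq1$ as above from now on.

\begin{defn}
A state is {\em admissible} if $b>0$, $|V|\leq b$, $\nu\leq e$ and $C_*\Theta\leq e$. For such a state we put
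$$
\zeta=1/h,\qquad m=\nu/b^2,\qquad d=\|\phi-\psi_*\|+e+e^2\lambda/b^2.
$$
\end{defn}

By (\ref{model}), $\zeta$ is the analogue of $\mu/\dot\mu$, and $|\zeta|=\lambda/b$ is the time scale of the collapse. The number $m$ compares $N$ with $b^2/\lambda$, which is the natural size of the acceleration of the field.

\section{Energy estimates}\label{sec:energy}

When the width halves, $b^2/\lambda$ roughly doubles. The key point is that $N$ grows more slowly than this, apart from a forcing term.

\begin{thm}[Slow growth of $N$]\label{growth}
There are $C_1,\delta_1>0$ with the following property. Take an admissible state at time $0$, with parameters $\lambda,h,b,\zeta$ and with $d+em\leq\delta_1$. Suppose that the solution exists on $[0,t_1]$, where $t_1\leq|\zeta|$, and that on this interval, in the same frame,
\beq\label{boot}
\tfrac14\lambda\leq\lambda(t)\leq2\lambda,\qquad\lambda|h(t)|+|V(t)|\leq10b.
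\eeq
Then on $[0,t_1]$, in this frame and in every frame $v'$ with $|v'-v|\leq10b$,
$$
N(t)\leq1.1N(0)+C_1b^2/\lambda.
$$
\end{thm}

\begin{proof}
Use the lump units of time $0$, so that $t_1\leq1/b$. Let $\NN=1.1\nu+\frac12C_1b^2$. We choose $C_1$ large and then $\delta_1$ small, and work on the largest initial interval on which $N\leq\NN$.

There, in the original units, $\|\phi(t)-\psi_*\|\leq d+e\lambda/b\leq C\sqrt d$. Since $b\leq Ce$ and $e(m+C_1)$ is small, we have $e\NN\leq b^2$, $\NN\leq b$ and $2\NN\leq e$. So Proposition \ref{static} applies at each time with $\beta=Cb$, where $C$ does not depend on $C_1$. Lemma \ref{energy} gives
\beq\label{grow}
|\EE-N^2|\leq C(e+C_1^{-1})\NN^2,\qquad|d\EE/dt|\leq Cb\,\NN(\|aq\|_4+b^2).
\eeq

We claim that for each $\eta>0$ there is $T$ such that, for $C_1$ large and then $\delta_1$ small, every subinterval $I$ of length $T$ satisfies
\beq\label{mean}
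\int_I\|aq\|_4\,dt\leq\eta T\NN.
\eeq
If not, (\ref{mean}) fails along a sequence with $d\ra0$ and $b^2/\NN\ra0$. Translate so that $I=[0,T]$, with a centre at $0$ at time $0$. Since $\|\phi_t\|\leq e\ra0$, Lemma \ref{lump} shows that a subsequence of $\phi(t)$ converges in $H^1_{loc}$, for each $t\in I$, to one fixed lump of width in $[\frac14,2]$.

Put $u=q/\NN$. By (\ref{Sq}), $\|Du\|+\|au\|\leq C$. As $a$ has a nonzero limit, the Poincar\'e inequality for $|u|$ bounds $u$ in $L^2_{loc}$. So $u$ is bounded in $C(I,H^1_{loc})\cap C^1(I,L^2_{loc})$, and a subsequence converges in $C(I,L^8_{loc})$. The term $(p\bar a-\bar pq)p/\NN$ is $O(b^2/\NN)$ in $L^2$. Hence, by (\ref{first}) and (\ref{second}), the limit is a solution of $D_t^2u=D_+D_-u$ with energy at most $C$. By (\ref{tail}) and (\ref{atail}), $\|au\|_4$ converges for each $t$ to its value at the limit. If $T$ is taken from Lemma \ref{rage}, with a suitable multiple of $\eta$, we have a contradiction. This proves the claim.

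Now divide $[0,t]$ into intervals of length $T$ and a remainder, on which we use (\ref{Sq}). Since $bt\leq1$, (\ref{grow}) and (\ref{mean}) give
$$
N(t)^2\leq\nu^2+C(\eta+Tb+e+C_1^{-1})\NN^2\leq\left(\tfrac1{1.21}+\tfrac1{10}\right)\NN^2<\NN^2,
$$
on choosing $\eta$, $C_1$ and $\delta_1$ in turn. So $N\leq\NN$ on all of $[0,t_1]$. By (\ref{Nchange}), the change of frame adds at most $Cb^2\leq\frac12C_1b^2$.
\end{proof}

\section{Collapse of a narrow lump}\label{sec:collapse}

We first show that the lump moves freely for half the time scale of the collapse.

\begin{prop}[One step]\label{step}
Given $M,\eta>0$ there is $\delta_2>0$ such that the following holds for every admissible state at time $0$ with $m\leq M$ and $d\leq\delta_2$. The solution exists up to $t'=|\zeta|/2$ and satisfies (\ref{boot}), and the centre moves by at most $C\lambda+e|\zeta|$. The state at time $t'$, with frame $v'=v+V(t')$ and the same $e$, is admissible. Its parameters satisfy
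\beq\label{stepest}
\left|\zeta'-\zeta-\tfrac12|\zeta|\right|\leq\eta|\zeta|,\qquad|b'-b|\leq\eta b,\qquad N'\leq1.1N+C_1b^2/\lambda.
\eeq
\end{prop}

\begin{proof}
It suffices to prove this, for large $k$, along a subsequence of any sequence of such states with $d_k\ra0$. Use the lump units of time $0$, and set
$$
\Phi_k(\tau,z)=\phi_k(\tau/b_k,z+v_k\tau/b_k).
$$
Then $\cd_\tau\Phi_k=p_k/(\Gamma_kb_k)$ and $D_\tau\cd_\tau\Phi_k=P_k/(\Gamma_kb_k)^2$.

Let $\tau_k\leq\frac12$ be maximal such that the solution exists and (\ref{boot}) holds for $\tau<\tau_k$. By Theorem \ref{growth} and Proposition \ref{static}, the quantities
\beq\label{limbounds}
\|\cd_\tau\Phi_k\|_4,\quad\|\hat D\cd_\tau\Phi_k\|,\quad\|D_\tau\cd_\tau\Phi_k\|,\quad b_k^{-2}(\|Dq_k\|+\|a_kq_k\|),\quad\|Da_k\|
\eeq
are bounded there in terms of $M$. In particular the solution continues beyond $\tau_k$.

Pass to a subsequence such that $\tau_k\ra\tau_\infty$, and such that $\Phi_k$ and $\cd_\tau\Phi_k$ converge in $L^2_{loc}$, uniformly in $\tau$, to $\Phi$ and $\Phi_\tau$. By Lemma \ref{lump}, each $\Phi(\tau)$ is constant or a degree one lump, and $\Phi(0)$ is a rotation of $U$. Since $\Phi(\tau)-\Phi(0)\in L^4$, the value at infinity does not change. So, after a fixed rotation and for as long as it is nonconstant,
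$$
\Phi=U\left(\frac{z-x(\tau)}{\mu(\tau)}\right),\qquad\mu(0)=1,\quad x(0)=0.
$$
By (\ref{limbounds}), $\mu$ and $x$ are locally of class $W^{2,\infty}$. By Step 2 of the proof of Proposition \ref{static}, and (\ref{model}),
\beq\label{parconv}
\lambda_k(\tau)\ra|\mu|,\qquad h_k(\tau)/b_k\ra\dot\mu/\mu,\qquad V_k(\tau)/b_k\ra\dot x,
\eeq
also along convergent sequences of times. In particular $|\dot\mu(0)|=1$ and $|\dot x(0)|\leq1$.

In the coordinate $w=\mu/(z-x)$, the acceleration $D_\tau\Phi_\tau$ equals $\ddot\mu/z+O(|z|^{-2})$ for large $z$. It lies in $L^2(\C)$ by (\ref{limbounds}). Hence $\ddot\mu=0$.

Next, $P_k=D_-q_k$ gives $D_\tau\Phi_\tau=D_-u$, where $u$ is a weak limit of $q_k/b_k^2$ and $au\in L^2$. Since $D_+a=0$,
$$
\left|\int\chi(z/R)\,\bar a\,D_-u\right|\leq C\|au\|_{L^2(|z|>R)}\ra0\qquad\mbox{as }R\ra\infty.
$$
Also $D_\tau a=D_-\Phi_\tau$, and $\int\ol{D_-\Phi_\tau}\,\Phi_\tau=0$ because $D_+\Phi_\tau=0$ and $\Phi_\tau=O(|z|^{-1})$. So the momentum $\int\bar a\,\Phi_\tau=-8\pi\dot x$ is constant.

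Thus $\mu$ and $x$ are affine in $\tau$, with $\frac12\leq|\mu|\leq\frac32$. By continuity $\Phi$ never becomes constant. Since $|\dot\mu/\mu|+|\dot x|\leq3$, (\ref{parconv}) shows that (\ref{boot}) holds strictly at $\tau_k$ for large $k$. (This is also true if $\tau_\infty=0$.) Hence $\tau_k=\frac12$, and the bound on the centre follows.

The bound on $N'$ is Theorem \ref{growth}. With (\ref{bv}) it gives $\nu'\leq C(M)e^2\leq e$, and (\ref{bv}) at time $t'$ gives $|v'|\leq e$. By (\ref{change}), $p_k'/b_k$ converges to $\Phi_\tau+\frac12\dot xa$, and is bounded in the norms of Step 2. Therefore $V_k'/b_k\ra0$ and, in the present units, $h_k'/b_k\ra\dot\mu/\mu(\frac12)$. So the new state is admissible. Finally $\mu(\frac12)/\dot\mu=\mu(0)/\dot\mu+\frac12$ and $|\dot\mu|=1$, which gives the rest of (\ref{stepest}).
\end{proof}

\begin{thm}[Collapse]\label{collapse}
Given $M,\delta>0$ there is $\delta_3>0$ such that the following holds. Take a continuous path of admissible states at time $0$, with a common $e$, on which $m\leq M$, $d\leq\delta_3$ and $\Re\zeta<0$. Suppose that $\arg(-\zeta)$ takes both of the values $\pm\frac1{10}$. Then the solution of some state on the path blows up, at a time $T$ with $0.98|\zeta|\leq T\leq1.03|\zeta|$, in the manner (iii) of Theorem \ref{main}. Its centre moves by at most $C\lambda+3e|\zeta|$ in all.
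\end{thm}

\begin{proof}
We may assume $M\geq2C_1$. Take $\eta\leq10^{-3}$, small compared with $\delta$. Let $I_0$ be a closed subinterval of the path on which $\theta=\arg(-\zeta)$ stays in $[-\frac1{10},\frac1{10}]$, and takes the two extreme values at its ends.

Apply Proposition \ref{step} on $I_0$. The new states depend continuously on the parameter, and $-\zeta'/|\zeta|$ is within $\eta$ of $e^{i\theta}-\frac12$. Hence $\Re\zeta'<0$ and $0.49\leq|\zeta'/\zeta|\leq0.51$. If $\theta=\pm\frac1{10}$ then $\pm\theta'>\frac1{10}$. So there is a closed subinterval $I_1\subset I_0$ on which $\theta'$ has the properties that $\theta$ had on $I_0$.

The step can be repeated. Indeed $\lambda'=b'|\zeta'|$, so (\ref{stepest}) gives
$$
m'=|\zeta'|N'/b'\leq0.6(m+C_1)\leq M.
$$
The quantity $e^2\lambda/b^2=e^2|\zeta|/b$ decreases. The steps take total time at most $1.03|\zeta|$, during which $\|\phi-\psi_*\|$ grows by at most $1.03\,e\lambda/b\leq C\sqrt{\delta_3}$. So $d\leq\delta_2$ at every stage, if $\delta_3$ is small.

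We obtain nested closed intervals $I_j$. For a parameter in their intersection, the solution exists up to $T=\frac12\sum_j|\zeta_j|$, which lies in the stated range. During the $j$th step $T-t$ is comparable to $|\zeta_j|$, and $\lambda(t)$ is comparable to $b_j|\zeta_j|$. Since $(1-\eta)^jb_0\leq b_j\leq Ce$, the bounds on $\lambda(t)$ in (iii) follow. In particular $\lambda(t)\ra0$, so the solution has no smooth continuation. The displacements of the centre are bounded by a geometric series, and the shape of the lump is given by Lemma \ref{lump}.
\end{proof}

\section{The adiabatic phase and proof of the main theorem}\label{sec:proof}

We need a variant of the theorem of \cite{spe} which allows perturbed data and covers any compact piece of a geodesic.

\begin{prop}\label{adiabatic}
Fix $K$, and a compact set in $T\M_n$ whose geodesics $\psi$ exist on $[0,\tau_1]$. For small $\eps$, smooth data within $K\eps^2$ of $(\psi(0),\eps\dot\psi(0))$ in $H^2\times H^1$ have a solution on $[0,\tau_1/\eps]$. In the frame $v=0$ it satisfies
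$$
\|\phi\|_{H^2}\leq C,\qquad\|p\|_{H^1}\leq C\eps,\qquad N+\|q\|_{H^1}\leq C\eps^2,
$$
where $C$ depends on $K$, $\tau_1$ and the compact set. Moreover $(\phi,\eps^{-1}\phi_t)(\tau/\eps)-(\psi,\dot\psi)(\tau)\ra0$ in $L^2$ as $\eps\ra0$, uniformly in $\tau$ and in the data.
\end{prop}

\begin{proof}
We have $\Theta\leq C\eps$ and $N(0)\leq C\eps^2$. Let $A$ exceed $\|\nabla\psi\|_4+1$ on all the geodesics, and work on the largest initial interval on which $\|\nabla\phi\|_4\leq A$ and $N\leq\eps$. There (\ref{boch}) and Ladyzhenskaya's inequality give $\|p\|_{H^1}\leq C\eps$, $\|\phi\|_{H^2}\leq C$ and $\|Dq\|+\|aq\|\leq C(N+\eps^2)$. As $\|a\|\geq1$, the Poincar\'e inequality gives $\|q\|_{H^1}\leq C(N+\eps^2)$. By Lemma \ref{energy},
$$
|\EE-N^2|\leq C\eps^2(N+\eps^2),\qquad|d\EE/dt|\leq C\eps(N+\eps^2)^2.
$$
Gronwall's inequality now yields $N\leq C\eps^2$.

Along any sequence $\eps\ra0$, a subsequence of $\phi(\tau/\eps)$ converges, in $C^1_\tau L^2$ and in $C^0_\tau W^{1,4}$, to a curve in $\M_n$ of class $W^{2,\infty}$. Its acceleration $D_\tau\cd_\tau\psi$ equals $D_-u$, where $u$ is a weak limit of $q/\eps^2$. Tangent vectors to $\M_n$ are annihilated by $D_+$, so they are orthogonal to the acceleration. Hence the limit is the geodesic with the limiting data. Both bootstrap inequalities are therefore strict for small $\eps$, and the interval is all of $[0,\tau_1/\eps]$.
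\end{proof}

It follows that $\lambda$, $h/\eps$ and $V/\eps$ converge uniformly to their values on $(\psi,\dot\psi)$. By (\ref{change}) and (\ref{Nchange}), in a frame $v=O(\eps)$ we still have $N=O(\eps^2)$, while $h$ changes by $o(\eps)$ and $V$ changes by $-v+o(\eps)$. The values on the geodesic are as follows.

\begin{lemma}\label{geopar}
Let $\omega\ra(0,y_*)$ in the chart (\ref{chart}), with $\dot\omega$ bounded and $|\mu|/|\dot\mu|^2\ra0$. Then, in the frame $v=0$,
$$
\lambda=\frac{(1+o(1))|\mu|}{1+|w_0|^2},\qquad h=(1+o(1))\frac{\dot\mu}\mu,\qquad V=\dot x-\frac{\bar w_0\dot\mu}{1+|w_0|^2}+o(|\dot\mu|).
$$
\end{lemma}

\begin{proof}
Write $\dot\psi=-\frac12\dot xa+\sigma$. The first term contributes exactly $\dot x$ to $V$, and nothing to $h$. The section $\sigma$ is holomorphic, and is $\dot\mu/(z-x)+O(1)$ near $x$. So $\|\sigma\|_4\leq C|\dot\mu||\mu|^{-1/2}$ and, by (\ref{boch}), $\|\hat D\sigma\|\leq C|\dot\mu/\mu|$. As in Step 2 of the proof of Proposition \ref{static}, we may therefore compute with the model $w=w_0+\mu/(z-x)$, in which only $\mu$ varies. The rotation $w\mapsto(w-w_0)/(1+\bar w_0w)$ takes this to $\mu'/(z-x+\bar w_0\mu')$, with $\mu'=\mu/(1+|w_0|^2)$. Now apply (\ref{model}).
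\end{proof}

\begin{proof}[Proof of Main Theorem]
We choose in turn $\tau_1$ close to $\tau_0$, a large integer $I$, and $\eps$ small. Put $s_i=2^{-i}(\tau_0-\tau_1)$ and $\tau_2=\tau_0-s_I$, and take $\OO$ and $\OO_\pm$ from Proposition \ref{sides}. By reducing $\delta$ in that proposition, we can arrange that $\OO$ lies in a compact set, independent of $I$, whose geodesics exist on $[0,\tau_1]$.

Let $\phi$ have data close to $\OO$, with associated geodesic $\wt\psi$. By Proposition \ref{adiabatic} it exists up to time $\tau_2/\eps$. At time $t_i=(\tau_0-s_i)/\eps$, for $0\leq i\leq I$, choose the frame $v_i$ equal to the value of $V$ in the frame $0$. Take $e=C\eps$, with $C$ so large that $|v_i|\leq e$ and $C_*\Theta\leq e$. By Lemma \ref{geopar}, $C$ can be chosen independently of $\tau_1$ and $I$.

We check the hypotheses of Theorem \ref{growth} on $[t_i,t_{i+1}]$. Here $o(1)$ denotes a quantity which is small once $\tau_1$ is near $\tau_0$ and $\eps$ is small. By Proposition \ref{simple}, $|\mu|/|\dot\mu|^2=o(1)$, and $|\mu|$ decreases by a factor $\frac12+o(1)$ over the interval. By (\ref{geo}), $\dot{\wt\omega}$ changes by $o(|\dot\mu|)$. Lemma \ref{geopar} and (\ref{tube}) now show that $b_i$ is comparable to $\eps|\dot\mu|$, that $d_i=o(1)$, that $t_{i+1}-t_i\leq|\zeta_i|$, and that
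$$
0.29\leq\frac{\lambda(t)}{\lambda_i}\leq1.7,\qquad|h(t)|\leq4|h_i|,\qquad|V(t)|+|v_{i+1}-v_i|=o(b_i).
$$
For fixed $I$ we have $N_i=O(\eps^2)$. So $\nu_i\leq e$ and $em_i\ra0$ as $\eps\ra0$. The states are thus admissible, and Theorem \ref{growth} gives
$$
N_{i+1}\leq1.1N_i+C_1b_i^2/\lambda_i.
$$

Now $b_i^2/\lambda_i$ is comparable to $\eps^2|\mu|/s^2$ at $s=s_i$, which grows by a factor of at least $1.9$ at each step. Also $N_0\leq C(\tau_1,K)\eps^2$, independently of $I$. Summing,
$$
m_I\leq C'(\tau_1,K)(1.1/1.9)^I+C,
$$
where $C$ is independent of $\tau_1$ and $I$. Let $M=C+1$, and take $\delta_3$ from Theorem \ref{collapse}. Fix $\tau_1$ so that $d_i\leq\min\{\delta_1/2,\delta_3\}$ for small $\eps$, and then fix $I$ so that $m_I\leq M$.

The state at time $t_I$ depends continuously on the Cauchy data, and at this time
$$
-\frac{\eps\zeta}{s_I}=(1+o(1))\,\frac{\wt\mu}\mu\,\frac{\dot\mu}{\dot{\wt\mu}}.
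$$
By (\ref{tube}), $\Re\zeta<0$ and $\eps|\zeta|\leq2s_I$. For data close to $\OO_\pm$ we have $\pm\arg(\wt\mu/\mu)>0.13$, and so $\pm\arg(-\zeta)>\frac1{10}$.

Theorem \ref{collapse} therefore applies to the given path. It yields a solution which blows up in the manner (iii), with $\tau_2<\eps T<\tau_2+3s_I$. This gives (i). Statement (ii) follows from Proposition \ref{adiabatic} for $\eps t\leq\tau_1$. After that time, both $\phi$ and $\psi$ move by at most $C(\tau_0-\tau_1)$ in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
On $3/\eps\leq|z|<4/\eps$ the map is uniformly close to the point $w=0$. Multiply $(w,w_t)$ by a cutoff $\chi(\eps z)$, equal to $1$ for $|z|\leq3/\eps$ and supported in $|z|<4/\eps$. Shrink lengths and times by the factor $\eps$, and extend by a constant to $\Sigma=\C/(10\Z+10i\Z)$.

This gives data of degree one, with $\psi_*$ constant. In the frame $v=0$, direct calculation and (\ref{model}) give
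$$
\lambda,\,b=(1+o(1))\eps,\qquad\zeta=-e^{-i\alpha}+o(1),\qquad V=o(\eps),
$$
together with $\nu\leq C(K)\eps^2$ and $\Theta\leq C\eps|\log\eps|^{1/2}$. With $e$ a suitable multiple of $\eps|\log\eps|^{1/2}$, the states are admissible, $m\leq C(K)$ and $d\ra0$.

Apply Theorem \ref{collapse}, with a smaller $\delta$ to allow for the rescaling. Some solution blows up at a time within $\frac1{10}$ of $1$, at a point $o(1)$ from the origin. In the cone $|z|+t<3$ it agrees with the rescaled planar solution, by finite speed of propagation.
\end{proof}

\begin{remark}\label{generic}
There are $c>0$ and a neighbourhood of $(\psi(0),\dot\psi(0))$ in $T\M_n$ such that, for almost every $(\psi_0,\psi_1)$ in it, the wave map with data $(\psi_0,\eps\psi_1)$ is smooth up to time $(\tau_0+c)/\eps$ for all small $\eps$.

Indeed, nearby geodesics stay in the chart (\ref{chart}) from time $\tau_1$ until $\tau_0+c$, unless $\mu$ reaches $0$. Geodesic flow preserves Liouville measure. So those which meet the hypersurface $|\mu|=r$ in this time have measure at most a constant times its area, which is $O(r|\log r|)$ by Lemma \ref{metric}. Let $r\ra0$ and apply Proposition \ref{adiabatic}.
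\end{remark}

\section*{Appendix: Asymptotics of the $L^2$ metric}

We prove Lemma \ref{metric}. Give $\mu$ the index $0$, and let subscripts on $w$ denote derivatives with respect to $\omega$. The metric is
$$
\gamma_{i\bar j}=\int_\Sigma\frac{4w_i\bar w_j}{(1+|w|^2)^2}.
$$
It is K\"ahler, since its two-form is the integral over $\Sigma$ of the product of the area form of $\Sigma$ with the pullback of that of $S^2$. The contribution from outside a small disc about $x$ is smooth in $\omega$, including at $\mu=0$.

Inside the disc put $\xi=z-x$ and $Y=\mu/\xi$. Then $w=Y+g(\xi,\omega)$ with $g$ holomorphic. Up to $\xi$ times a holomorphic function of $(\xi,\omega)$, the product $\xi w_i$ equals $1$ for the coordinate $\mu$, $Y$ for the coordinate $x$, and $0$ otherwise. So the disc contributes
$$
J[F]=\int F(\mu/\xi,\xi,\mu,y)\frac{d^2\xi}{|\xi|^2}.
$$
Here $F$ is smooth and compactly supported in $\xi$, and each derivative of $F$ which has order $k$ in $Y$ is $O((1+|Y|)^{-2-k})$. Further, $F(0,0,\mu,y)$ is positive if $i=j=0$, and vanishes otherwise. The operators $\VV$ preserve this class of integrals, and also the vanishing. For example, $\mu\cd_\mu J[F]=J[Y\cd_YF+\mu\cd_\mu F]$.

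Splitting the integral at $|\xi|=|\mu|$ gives $J[F]=2\pi F(0,0,0,y)\,\ell+O(1)$. Using $Y$ as the variable of integration, dominated convergence and the Cauchy--Pompeiu formula give
$$
\mu\cd_\mu J[F]\ra\int Y\cd_YF(Y,0,0,y)\frac{d^2Y}{|Y|^2}=-\pi F(0,0,0,y)\qquad\mbox{as }\mu\ra0,
$$
uniformly in $y$. Hence, for each $k\geq0$,
\begin{align*}
\VV^k\gamma_{0\bar0}&=O(\ell),&\VV^k\mu\cd_\mu\gamma_{0\bar0}&=O(1),\\
\VV^k\gamma_{i\bar j}&=O(1),&\VV^k\mu\cd_\mu\gamma_{i\bar j}&=o(1)\qquad\mbox{if }(i,j)\neq(0,0),
\end{align*}
and $\gamma_{0\bar0}\geq c\ell$. The same substitution shows that the $y$ block converges to the direct sum of the metric of $\M_{n-1}$ and $4\pi|dx|^2$, which is positive definite. This proves the first claim of the lemma.

It follows that the entries of the inverse matrix, and their $\VV$ derivatives, are $O(1/\ell)$ if either index is $0$, and $O(1)$ otherwise. The Christoffel symbols $G^i_{jk}=\gamma^{i\bar l}\cd_j\gamma_{k\bar l}$ are symmetric in $j,k$. If $(j,k)\neq(0,0)$ we may take $j\neq0$, and then $G^i_{jk}$ and $\VV G^i_{jk}$ are bounded. Finally, $\mu G^i_{00}=\gamma^{i\bar l}\mu\cd_\mu\gamma_{0\bar l}$ and its $\VV$ derivatives are $O(1/\ell)+o(1)$. This gives (\ref{geo}).\hfill$\Box$

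\end{document}
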